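\documentclass[a4paper]{article}
\usepackage{latexsym, amssymb, amsmath, amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\title{On products of an abelian group\\ and a nilpotent group of class $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=AB$ be an arbitrary group with an abelian subgroup $A$ and a nilpotent subgroup $B$ of class at most $2$. It is proved that the fourth derived subgroup of $G$ lies in a product of nilpotent normal subgroups of class at most $3$. In particular, $G$ is hyperabelian and cannot be a non-abelian simple group. Moreover, $G$ is an extension of a locally finite group by a soluble group of derived length at most $15$, and $G$ is soluble if one of the factors has finite Pr\"ufer rank. It follows that $G$ is polycyclic if both factors are finitely generated, and locally finite if both are periodic.
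\end{abstract}

\section{Introduction}

Almost everything known about an arbitrary product $G=AB$ of two subgroups goes back to the theorem of N.~It\^o that $G''=1$ whenever $A$ and $B$ are abelian (see \cite[Theorem 2.1.1]{AFG}). For finite groups there is in addition the theorem of O.~Kegel and H.~Wielandt that a product of two nilpotent subgroups is soluble (see \cite[Chapter 2]{AFG}). A basic problem of the theory is to find out what remains of these theorems for infinite groups whose factors are not abelian. The difficulty is always to produce a first normal subgroup. Once $G$ is known to be soluble, there are strong theorems which carry finiteness conditions from $A$ and $B$ over to $G$.

One way to weaken It\^o's hypothesis is to pass to finite extensions of abelian groups. For instance, B.~Amberg and Ya.~Sysak \cite{AS} proved solubility when each factor is abelian or contains a quasicyclic subgroup of index $2$. The other way is to admit nilpotent factors. Here positive results have been obtained under additional assumptions, by Kegel \cite{Ke} for linear groups and by D.~Zaitsev \cite{Za} for products of an abelian group and a group with finite derived subgroup. For a finite group $G=AB$ with $A$ abelian, L.~Kazarin \cite{Ka} showed that the center of $B$ lies in a soluble normal subgroup.

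The first case beyond It\^o's theorem is that of an abelian group $A$ and a nilpotent group $B$ of class $2$. Such a product can have derived length $4$, by an example of J.~Cossey and S.~Stonehewer \cite{CS}. If it is finite, its third derived subgroup is nilpotent by a theorem of E.~Pennington \cite{Pen}. For infinite groups it does not seem to have been known whether such a product can be a non-abelian simple group, even when both factors are finitely generated. We prove the following structure theorem, in which no finiteness condition is imposed.

\begin{theorem}\label{Main} Let the group $G=AB$ be the product of an abelian subgroup $A$ and a nilpotent subgroup $B$ of class at most $2$. Then $G$ has a normal subgroup $N$ such that
\begin{itemize}
\item[1)] the factor group $G/N$ is soluble of derived length at most $4$;
\item[2)] $N$ is generated by normal subgroups of $G$, each of which is nilpotent of class at most $3$.
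\end{itemize}
\end{theorem}

Recall that a group is hyperabelian if each of its non-trivial factor groups has a non-trivial abelian normal subgroup. The hypothesis of Theorem \ref{Main} passes to factor groups, and so we obtain at once

\begin{corollary}\label{hyp} Every product of an abelian group and a nilpotent group of class at most $2$ is hyperabelian. In particular, it is not a non-abelian simple group. \end{corollary}

The factorization of the alternating group of degree $5$ by a cyclic group of order $5$ and an alternating group of degree $4$ shows that it is not enough to assume $B$ metabelian. The next theorem gives solubility in two large classes of cases.

\begin{theorem}\label{Sol} Let $G=AB$ be as in Theorem \ref{Main}.
\begin{itemize}
\item[1)] The subgroup $G^{(15)}$ is locally finite. In particular, if $G$ is torsion-free, then it is soluble of derived length at most $15$.
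\item[2)] If $A$ or $B'$ has finite Pr\"ufer rank $r$, then $G^{(5)}$ is nilpotent of class at most $3r$. In particular, $G$ is soluble if one of the factors is finitely generated.
\end{itemize}
\end{theorem}

This removes the solubility hypothesis from the classical theorems on finiteness conditions for the products under consideration.

\begin{corollary}\label{fin} Let $G=AB$ be as in Theorem \ref{Main}. If both $A$ and $B$ are polycyclic, Chernikov, minimax, of finite Pr\"ufer rank or locally finite, then $G$ has the same property. \end{corollary}

There are also uniform consequences. The second one was proved for two abelian factors, with an explicit bound, by R.~Howlett \cite{Ho}.

\begin{corollary}\label{law} There is a non-trivial law which holds in all groups $G=AB$ as in Theorem \ref{Main}. If the exponents of $A$ and $B$ divide $n$, then the exponent of $G$ is bounded by a function of $n$. \end{corollary}

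We do not assert that $G$ is soluble in all cases. For comparison, a Lie algebra which is the sum of an abelian and a nilpotent subalgebra need not be soluble in characteristic $2$ (A.~Petravchuk \cite{Pet}). Our method also does not reach factors $B$ of class $3$ or more.

The proof of Theorem \ref{Main} is elementary. The cosets of $B$ form an abelian group on which $A$ acts by translations. A calculation modelled on It\^o's attaches to any three cosets $x,y,u$ an element which is central in the stabilizer of $y+u-x$. This element is defined without reference to $A$, whereas the coset $y+u-x$ depends on $A$. Playing these two facts against each other, we show that the normal closure of the element is nilpotent.

We write $[g,h]=g^{-1}h^{-1}gh$, and $\langle S\rangle^G$ is the normal closure of a subset $S$ of $G$. The terms of the derived series and of the lower central series of $G$ are denoted by $G^{(n)}$ and $\gamma_n(G)$. For a prime $p$, a $p'$-group is a periodic group without elements of order $p$. The standard facts on isolators and Mal'cev completions of nilpotent groups that we use can be found in \cite{Kh} and \cite{LR}.

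\section{Preliminary lemmas}

Let $G=AB$ be a group with an abelian subgroup $A$. The following notation is kept throughout the paper. The group $G$ acts from the left on the set $X$ of cosets $gB$, and $G_x$ is the stabilizer of $x\in X$. Since $A$ is transitive on $X$, we have $G=AG_x$ for every $x$. We identify $X$ with $A/(A\cap B)$ and write this group additively. Thus $B=G_0$, an element $a\in A$ acts as the translation by $a(0)$, and all translations occur in this way. The action of $G$ need not be faithful.

If $R$ is a normal subgroup of $G$, the same construction applies to the group $G/R=(AR/R)(BR/R)$. The natural map from $X$ onto the set of cosets of $BR$ is a homomorphism of abelian groups which commutes with the action of $G$. Its fibres are the orbits of $R$, so that its kernel is the orbit $R(0)$. The stabilizer in $G/R$ of the image of $x$ is the image of $G_x$. We write $x\equiv y \pmod R$ if $x$ and $y$ have the same image.

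\begin{lemma}\label{cen} Let $x\in X$, let $S$ be a subset of $Z(G_x)$ and put $Q=\langle S\rangle^G$. If an element $g=ah$ with $a\in A$ and $h\in G_x$ centralizes $S$, then $a$ centralizes $Q$. In particular, $g(x)\equiv x\pmod{C_G(Q)}$. \end{lemma}

\proof The element $a=gh^{-1}$ centralizes $S$ and therefore all conjugates of $S$ under the abelian group $A$. These generate $Q$, because $G=AG_x$. Finally, $g(x)=a(x)$.\qed\medskip

For a normal subgroup $Q$ of $G$ define normal subgroups $C_i(Q)$ of $G$ by
$$C_0(Q)=1,\qquad C_{i+1}(Q)=\{g\in G\mid [Q,g]\le C_i(Q)\}.$$
If $Q\le C_n(Q)$, then $Q$ is nilpotent of class at most $n$.

\begin{lemma}\label{two} Let $v,w\in X$, let $c\in Z(G_v)\cap Z(G_w)$ and put $Q=\langle c\rangle^G$. Then $v\equiv w\pmod{C_2(Q)}$. \end{lemma}

\proof Choose $a\in A$ with $a(v)=w$. Then $c_1=a^{-1}ca$ belongs to $Z(G_v)$. Writing an arbitrary element $f\in G$ as $f=a_1h$ with $a_1\in A$ and $h\in G_v$, we find
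$$a^{-1}(fcf^{-1})a=a^{-1}a_1ca_1^{-1}a=a_1c_1a_1^{-1}=fc_1f^{-1}.$$
Applying this to $gf$ and to $f$, where $g\in G$, we obtain
$$a^{-1}g(fcf^{-1})g^{-1}a=gfc_1f^{-1}g^{-1}=ga^{-1}(fcf^{-1})ag^{-1}.$$
Hence $a^{-1}g$ and $ga^{-1}$ induce the same automorphism of $Q$. Thus $a$ is central in $G$ modulo $C_1(Q)$, and so $a\in C_2(Q)$.\qed\medskip

The elements of $B$ do not in general act additively on $X$. For $y,u\in X$ we write $y\perp u$ if
$$b(y+u)=b(y)+b(u)\quad\text{for all } b\in B.$$
This relation is symmetric.

\begin{lemma}\label{perp} If $y\perp u$, then $y\perp -u$, and $b(y)\perp b(u)$ for every $b\in B$. \end{lemma}

\proof Since $G=AB$, we have $g(y+u)=g(y)+g(u)-g(0)$ for all $g\in G$. Let $g$ be the translation by $-u$ followed by an element $b\in B$. Then this equality reads $b(y)=b(y-u)-b(-u)$, so that $y\perp -u$. Further, for $b,b_1\in B$ we have $b_1(b(y)+b(u))=b_1b(y+u)=b_1b(y)+b_1b(u)$.\qed\medskip

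The remaining lemmas of this section are not needed for Theorem \ref{Main}.

\begin{lemma}\label{sel} Let $V$ be an abelian group of Pr\"ufer rank at most $r$ which is generated by a finite family of subgroups, and let $p$ be a prime. Then at most $r$ members of the family generate a subgroup $W$ such that $V/W$ is a $p'$-group. \end{lemma}

\proof Write $V$ additively and let $V_1,\dots,V_n$ be a minimal subfamily whose sum $W$ has this property. Put $W_i=\sum_{j\ne i}V_j$. By minimality there is an element $v_i\in V_i$ whose order modulo $W_i$ is infinite or divisible by $p$. If $\sum e_iv_i=0$ with integers $e_i$, then $e_iv_i\in W_i$ and so $p$ divides $e_i$ for every $i$. Hence $\langle v_1,\dots,v_n\rangle$ maps onto an elementary abelian group of order $p^n$, and $n\le r$.\qed\medskip

We also quote two known results. The first is due to Petravchuk (see \cite[Section 7]{Bu}). The second collects theorems of several authors, among them Amberg, Lennox and Roseblade, Sysak, Wilson and Zaitsev (see \cite[Chapters 3 and 4]{AFG}).

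\begin{lemma}\label{Lie} A finite-dimensional Lie algebra over a field of characteristic different from $2$ which is the sum of an abelian subalgebra and a nilpotent subalgebra of class at most $2$ is soluble of derived length at most $10$. \end{lemma}

\begin{lemma}\label{known} If a soluble group is the product of two subgroups which are both polycyclic, Chernikov, minimax, of finite Pr\"ufer rank or periodic, then it has the same property. \end{lemma}

\section{Nilpotent normal subgroups of the product}

From now on $A$ is abelian and $B$ is nilpotent of class at most $2$. For $k\in Z(B)$ and $x=gB\in X$ the element $k_x=gkg^{-1}$ depends only on $k$ and $x$, and
\begin{equation}\label{conj}
gk_xg^{-1}=k_{g(x)}\quad\text{for all } g\in G \text{ and } x\in X.
\end{equation}
Put $K=B'$ and $K_x=\{k_x\mid k\in K\}$, so that $K_x\le Z(G_x)$. For $k,l\in K$ and $x,y,u\in X$ we consider the commutator
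$$c_{k,l}(x;y,u)=[\,k_x^{-1}k_y,\; l_x^{-1}l_u\,].$$
It follows from (\ref{conj}) that
\begin{equation}\label{equi}
g\,c_{k,l}(x;y,u)\,g^{-1}=c_{k,l}(g(x);g(y),g(u))\quad\text{for all } g\in G.
\end{equation}
In particular, every such commutator is conjugate under $A$ to one with $x=0$. Note also that its image in a factor group of $G$ is the commutator formed in the same way from the images of $k,l,x,y,u$.

\begin{lemma}\label{par} Let $c=c_{k,l}(0;y,u)$. Choose $a,t\in A$ with $a(0)=y$ and $t(0)=u$, and write
$$la=a_1b_1,\qquad kt=t_1b_2\qquad\text{with } a_1,t_1\in A \text{ and } b_1,b_2\in B.$$
Then $c=(at)[b_2,b_1](at)^{-1}$. In particular, $c\in K_{y+u}$. \end{lemma}

\proof We have $k_y=aka^{-1}$ and $l_u=tlt^{-1}$. As $k$ and $l$ are central in $B$, it follows that $lk_yl^{-1}=a_1ka_1^{-1}$ and $kl_uk^{-1}=t_1lt_1^{-1}$. Put
$$f=lk_yl^{-1}l_u\quad\text{and}\quad g=kl_uk^{-1}k_y.$$
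Using that $A$ is abelian, we compute
\begin{align*}
f\cdot at&=a_1ka_1^{-1}\cdot tla=a_1ka_1^{-1}\cdot ta_1b_1=a_1ktb_1=a_1t_1b_2b_1,\\
g\cdot at&=t_1lt_1^{-1}\cdot akt=t_1lt_1^{-1}\cdot at_1b_2=t_1lab_2=a_1t_1b_1b_2.
\end{align*}
Therefore $(at)^{-1}g^{-1}f(at)=[b_2,b_1]$. On the other hand, $k$ and $l$ commute, so that
$$g^{-1}f=k_y^{-1}kl_u^{-1}k^{-1}lk_yl^{-1}l_u=(k_y^{-1}k)(l_u^{-1}l)(k^{-1}k_y)(l^{-1}l_u)=c.$$
The last assertion holds because $[b_2,b_1]\in K$ and $at(0)=y+u$.\qed\medskip

The next lemma shows that $c$ has further fixed points when $y\perp u$.

\begin{lemma}\label{fix} Let $c=c_{k,l}(0;y,u)$ and $v=y+u$. If $y\perp u$, then $c$ fixes the points $v+y$, $v+u$ and $v+y-u$. \end{lemma}

\proof We keep the notation of Lemma \ref{par}. Since $at$ acts as the translation by $v$, it has to be shown that $m=[b_2,b_1]$ fixes $y$, $u$ and $y-u$. Put $\kappa=k^{-1}b_2$ and $\lambda=l^{-1}b_1$. These are elements of $B$, and $m=[\kappa,\lambda]$ because $k$ and $l$ are central in $B$. As $a_1(0)=l(y)$ and $t_1(0)=k(u)$, we have
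$$b_1(z)=l(z+y)-l(y)\quad\text{and}\quad b_2(z)=k(z+u)-k(u)$$
for all $z\in X$. Hence $\lambda$ fixes every point $z$ with $z\perp y$, and $\kappa$ fixes every point $z$ with $z\perp u$. In particular, $\lambda(u)=u$ and $\kappa(y)=y$.

Let $z\perp y$. Then $\kappa(z)\perp y$ by Lemma \ref{perp}, so that $\lambda$ fixes both $z$ and $\kappa(z)$. Thus $m(z)=\kappa^{-1}\lambda^{-1}\kappa\lambda(z)=z$. Similarly, if $z\perp u$, then $\kappa$ fixes both $z$ and $\lambda(z)$, and again $m(z)=z$. By Lemma \ref{perp} we have $y\perp -u$, and so $m$ fixes $y$, $u$ and $-u$. Finally, $m\in B$ and $y\perp -u$ imply that $m(y-u)=m(y)+m(-u)=y-u$.\qed

\begin{theorem}\label{nil} For all $k,l\in K$ and $x,y,u\in X$ the normal closure of $c_{k,l}(x;y,u)$ in $G$ is nilpotent of class at most $3$. \end{theorem}

\proof We may assume that $x=0$. Put $c=c_{k,l}(0;y,u)$, $v=y+u$, $Q=\langle c\rangle^G$ and $C_i=C_i(Q)$. By Lemma \ref{par} we have $c\in K_v$.

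Let $b\in B$. By (\ref{equi}) and Lemma \ref{par},
$$bcb^{-1}=c_{k,l}(0;b(y),b(u))\in K_{b(y)+b(u)}.$$
Hence $c$ also belongs to $K_w$, where $w=b^{-1}(b(y)+b(u))$. Lemma \ref{two} yields $v\equiv w\pmod{C_2}$, that is,
$$b(y+u)\equiv b(y)+b(u)\pmod{C_2}.$$
This holds for every $b\in B$. Thus the images of $y$ and $u$ are in the relation $\perp$ belonging to the factorized group $G/C_2$.

Now let $e$ be one of the elements $y$, $u$ and $y-u$. By Lemma \ref{fix}, applied to $G/C_2$, the image of $c$ lies in the stabilizer of the image of $v+e$. Therefore $K_{v+e}$ centralizes $c$ modulo $C_2$. The centralizer of $QC_2/C_2$ in $G/C_2$ is $C_3/C_2$. Hence Lemma \ref{cen}, applied to $G/C_2$, shows that $g(v)\equiv v\pmod{C_3}$ for all $g\in K_{v+e}$. In other words, $K_{v+e}\le G_vC_3$, and since $K_v$ is central in $G_v$, it follows that $[K_{v+e},K_v]\le C_3$. Conjugating by elements of $A$, we obtain
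$$[K_{z+e},K_z]\le C_3\quad\text{for all } z\in X.$$
In particular, the abelian subgroups $K_0$, $K_y$ and $K_u$ centralize one another modulo $C_3$. But $c$ is a commutator of two elements of the subgroup which they generate. Thus $c\in C_3$, so that $Q\le C_3$ and $Q$ is nilpotent of class at most $3$.\qed\medskip

{\bf Proof of Theorem \ref{Main}.} Let $N$ be the subgroup generated by all commutators $c_{k,l}(x;y,u)$. It is normal in $G$ by (\ref{equi}), and statement 2) holds by Theorem \ref{nil}.

The factor group $G/\langle K\rangle^G$ is a product of two abelian subgroups, so that $G''\le\langle K\rangle^G$ by It\^o's theorem. Let $D$ be the subgroup generated by all elements $k_x^{-1}k_y$ with $k\in K$ and $x,y\in X$. By (\ref{conj}) it is normal in $G$, and $K$ is central in $G$ modulo $D$. Hence $G'''\le D$. Since $k_x^{-1}k_y=(k^{-1}k_x)^{-1}(k^{-1}k_y)$, the subgroup $D$ is already generated by the elements $k^{-1}k_y$. The commutator of two of these is of the form $c_{k,l}(0;y,u)$ and so lies in $N$. Therefore $G^{(4)}\le D'\le N$.\qed

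\section{Solubility of the product}

We keep the notation of the preceding section. Let $\Sigma$ be the set of all elements of $K$ which are conjugate in $G$ to some commutator $c_{k,l}(x;y,u)$. By Lemma \ref{par} we have $N=\langle\Sigma\rangle^G$. If $S$ is a finite subset of $\Sigma$, then $\langle S\rangle^G$ is nilpotent of class at most $3|S|$ by Theorem \ref{nil} and Fitting's theorem. Every finite subset of $N$ lies in one of these subgroups. In particular, $N$ is locally nilpotent.

\begin{lemma}\label{tf} Let $S$ be a subset of $Z(B)$ such that $Q=\langle S\rangle^G$ is torsion-free and nilpotent. Then the derived length of $Q$ is at most $11$. \end{lemma}

\proof Let $n\ge1$ be the class of $Q$ and let $Q_i$ be the isolator of $\gamma_i(Q)$ in $Q$. Then $Q_i$ is normal in $G$, the factor group $Q/Q_i$ is torsion-free, $[Q_i,Q_j]\le Q_{i+j}$ and $Q_{n+1}=1$. For $i\ge1$ put $H_i=C_G(Q/Q_{i+1})$, so that $Q\le H_1$ and $H_n=C_G(Q)$. Lemma \ref{cen}, applied to $G/Q_{i+1}$, gives
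\begin{equation}\label{fact}
H_i=(A\cap H_i)(B\cap H_i).
\end{equation}
By the three subgroup lemma and induction on $j$ we have $[\gamma_j(Q),H_i]\le Q_{i+j}$. Since roots are unique in $Q/Q_{i+j}$, it follows that $[Q_j,H_i]\le Q_{i+j}$. Another application of the three subgroup lemma yields $[H_i,H_j]\le H_{i+j}$. Moreover, if $q\in Q$ and $h\in H_i$, then $[q,h^e]\equiv[q,h]^e$ modulo $Q_{i+2}$ for every integer $e$, and so $H_i/H_{i+1}$ is torsion-free. Thus $H=H_1/H_n$ is a torsion-free nilpotent group.

Let $L$ be the rational Lie algebra of the Mal'cev completion of $H$. Denote by $L_i$, $\mathfrak a$ and $\mathfrak b$ the subspaces spanned by the logarithms of the images of $H_i$, $A\cap H_1$ and $B\cap H_1$, respectively. Then $\mathfrak a$ is an abelian subalgebra and $\mathfrak b$ is a nilpotent subalgebra of class at most $2$. Also $L_1=L$, $[L_i,L_j]\subseteq L_{i+j}$ and $L_i=0$ for $i\ge n$. By (\ref{fact}) and the Baker--Campbell--Hausdorff formula,
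$L_i=(\mathfrak a\cap L_i)+(\mathfrak b\cap L_i)+L_{i+1}$. Downward induction on $i$ now gives
$$L_i=(\mathfrak a\cap L_i)+(\mathfrak b\cap L_i).$$

Call a subspace $V$ of $L$ split if $V=(\mathfrak a\cap V)+(\mathfrak b\cap V)$. By the last equality, every finite-dimensional subspace of $L_i$ lies in a finite-dimensional split subspace of $L_i$. Given a finite subset of $L$, choose a finite-dimensional split subspace $V_1$ containing it. For $m\ge2$ choose successively finite-dimensional split subspaces $V_m$ of $L_m$ containing all $[V_i,V_j]$ with $i+j=m$. Then $V_1+V_2+\dots+V_n$ is a finite-dimensional split subalgebra, and its derived length is at most $10$ by Lemma \ref{Lie}. Hence $L$, and with it $H$, has derived length at most $10$. This means that $Q^{(10)}\le C_G(Q)$, and so $Q^{(11)}=1$.\qed

\begin{lemma}\label{rank} If $A$ or $B'$ has finite Pr\"ufer rank $r$, then $N'$ is nilpotent of class at most $3r$. \end{lemma}

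\proof It suffices to show that $\gamma_{3r+1}(Q')=1$, where $Q=\langle S\rangle^G$ and $S$ is a finite subset of $\Sigma$. Fix a prime $p$. We claim that there is a subset $S_0$ of $S$ with $|S_0|\le r$ such that, for $R=\langle S_0\rangle^G$, the derived subgroup of $Q/R$ is a $p'$-group.

Suppose first that $B'$ has rank $r$. By Lemma \ref{sel} we can choose $S_0$ so that $\langle S\rangle/\langle S_0\rangle$ is a $p'$-group. Then the nilpotent group $Q/R$ is generated by $p'$-elements and so is itself a $p'$-group.

Suppose next that $A$ has rank $r$, so that $X$ has rank at most $r$. For normal subgroups $R_1,R_2$ of $G$ we have $R_1R_2(0)=R_1(0)+R_2(0)$, because the orbits of $R_1$ are the cosets of $R_1(0)$. Hence the subgroup $Q(0)$ of $X$ is the sum of the subgroups $\langle s\rangle^G(0)$ with $s\in S$. By Lemma \ref{sel} we can choose $S_0$ so that $Q(0)/R(0)$ is a $p'$-group. To prove the claim we pass to $G/R$ and thus assume that $Q(0)$ is a $p'$-group.

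Let $s\in S$, $x\in X$ and $g\in Q$, and write $g^{-1}=a^{-1}h$ with $a\in A$ and $h\in G_x$. Then $[s_x,g]=[s_x,a]$. By Lemma \ref{cen}, applied to $G/Q'$, the element $a$ centralizes $Q/Q'$, and therefore also $Q'/\gamma_3(Q)$. Consequently
$$[s_x,a^e]\equiv[s_x,a]^e\pmod{\gamma_3(Q)}$$
for every integer $e$. Since $a^{-1}(x)=g^{-1}(x)$, the translation $a$ is by an element of $Q(0)$. Hence $a^e\in G_x$ for some $e$ prime to $p$, and then $[s_x,g]^e\in\gamma_3(Q)$. As $Q$ is generated by the elements $s_x$, it follows that $Q'/\gamma_3(Q)$ is a $p'$-group. Since $Q$ is nilpotent, $Q'$ is a $p'$-group too, and the claim is proved.

Returning to the original group, we see that the nilpotent group $Q'$ has the normal subgroup $Q'\cap R$ of class at most $3r$, and the factor group is a $p'$-group. By the theory of isolators, $\gamma_{3r+1}(Q')$ is then a $p'$-group. As $p$ was arbitrary, this subgroup is trivial.\qed\medskip

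{\bf Proof of Theorem \ref{Sol}.} The elements of finite order in the locally nilpotent group $N$ form a locally finite normal subgroup $T$ of $G$. For every finite subset $S$ of $\Sigma$ the image of $\langle S\rangle^G$ in $G/T$ is torsion-free and nilpotent, so that its derived length is at most $11$ by Lemma \ref{tf}. Hence $N^{(11)}\le T$. Since $G^{(4)}\le N$, we obtain $G^{(15)}\le T$, which is statement 1). Statement 2) follows from Lemma \ref{rank}, because $G^{(5)}\le N'$ and finitely generated nilpotent groups have finite Pr\"ufer rank.\qed\medskip

{\bf Proof of Corollary \ref{fin}.} In the first four cases $A$ has finite Pr\"ufer rank. Thus $G$ is soluble by Theorem \ref{Sol}, and Lemma \ref{known} applies. If $A$ and $B$ are locally finite, then the soluble group $G/G^{(15)}$ is periodic by Lemma \ref{known} and so locally finite. As $G^{(15)}$ is locally finite, so is $G$.\qed\medskip

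{\bf Proof of Corollary \ref{law}.} A Cartesian product of groups satisfying the hypothesis of Theorem \ref{Main} satisfies this hypothesis again. Let $\delta$ be the commutator word which defines the fifteenth derived subgroup. By Theorem \ref{Sol} its values have finite order in all these groups. If the orders were unbounded, then $\delta$ would have a value of infinite order in a suitable Cartesian product. Hence there is a positive integer $e$ such that the law $\delta^e=1$ holds in all of them.

In the same way, if there were groups with elements of arbitrarily large order and with factors of exponent dividing $n$, then their Cartesian product would be a non-periodic group with locally finite factors. This contradicts Corollary \ref{fin}.\qed

\end{document}
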